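\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Wa}{W_{app}}
\newcommand{\wn}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
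\newtheorem{remark}{Remark}

\begin{document}

\title[A Nash-Moser theorem for rotating magnetohydrodynamics]{A Nash-Moser theorem for rapidly rotating magnetohydrodynamics. Application to Taylor's magnetostrophic model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taylor's magnetostrophic model (1963) describes the magnetic field of a rapidly rotating conducting fluid when inertia and viscosity are neglected. It is a constrained, nonlocal system in which a third order quasilinear term faces only a second order diffusion. We prove that it is locally well-posed on the three-dimensional torus, for smooth data of arbitrary size satisfying an explicit stability condition. We also justify it, for prepared data, as the limit of the viscous and resistive MHD equations when the rotation rate tends to infinity. Both results follow from a Nash-Moser theorem whose constants do not depend on the rotation rate.
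\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}

This paper deals with the Cauchy problem for the singular system
\begin{equation}\label{MHD}
\left\lbrace
\begin{array}{l}
\eps(\dt u+u\cdot\nabla u-\nu\Delta u)+e\times u+\nabla p=B\cdot\nabla B,\\
\dt B-\Delta B=B\cdot\nabla u-u\cdot\nabla B,\\
\dive u=\dive B=0,
\end{array}\right.
\end{equation}
on $\T^3=(\R/2\pi\mathbb Z)^3$, where $e=(0,0,1)$ and $u$ has zero mean. It governs the velocity $u$ and the magnetic field $B$ of a conducting fluid rotating about $e$. The magnetic Prandtl number $\nu>0$ is fixed, $\eps$ is inversely proportional to the rotation rate, and $B$ is scaled so that the Lorentz and Coriolis forces are comparable, as in the core of the Earth. For $\eps=0$ the first equation becomes
\begin{equation}\label{Taylor}
e\times u+\nabla p=B\cdot\nabla B,
\end{equation}
and the resulting system is \emph{Taylor's model} \cite{Taylor}. Two basic questions are whether this model is well-posed, and whether it describes the solutions of (\ref{MHD}) as $\eps\to0$.

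The curl of (\ref{Taylor}) reads $\partial_3u=-\curl(B\cdot\nabla B)$. The vertical average of the right-hand side must therefore vanish (\emph{Taylor's constraint}), and the vertical average of $u$ is the unknown which maintains this constraint. Moreover $u$ costs two derivatives of $B$, so that the induction equation contains a quasilinear term of order three, which the diffusion cannot control. This term cancels in the energy identity. For a perturbation $(u,b)$ of a field $B$, however, there remains $\int(\curl B\times b)\cdot u$, which has the same order as the dissipation and a large coefficient when $B$ is large.

Taylor's model is a standard tool in dynamo theory, and the construction and numerical evolution of fields satisfying the constraint have been much studied (e.g. \cite{LIJ,WR}). Rigorous results on rapidly rotating MHD mostly concern other regimes, in which $B$ is a perturbation of a uniform field (e.g. \cite{DDG,FV}). The closest work is that of Gallagher and G\'erard-Varet \cite{GGV}. They drew attention to the lack of a mathematical theory for Taylor's model and to the loss of derivatives, and obtained well-posedness results on the torus for its linearizations around special fields. To our knowledge, both questions have remained open for the nonlinear equations.

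We answer them positively for smooth fields of \emph{arbitrary size} which are stable in the sense of Definition \ref{defstable}. Theorem \ref{thWP} gives existence, uniqueness and Lipschitz dependence for Taylor's model. Theorem \ref{thjustif} shows that, for prepared data, the solutions of (\ref{MHD}) exist on any compact time interval on which the solution of Taylor's model is smooth and stable, and are $O(\eps)$ close to it.

The strategy is due to Alvarez-Samaniego and Lannes \cite{AL}, who devised it for shallow water models. One proves for the linearized equations a tame estimate which may lose derivatives but is uniform in the singular parameter; a Nash-Moser scheme then yields both the solutions and the error estimates. We also need their observation \cite[Proposition 1]{AL} that the linearized operator may be altered by a term which vanishes on solutions. Their theorem cannot be quoted directly, because the singular term $\eps^{-1}B\cdot\nabla B$ is nonlinear and our estimates involve arbitrarily many time derivatives. We therefore give the iteration in full, in a simplified form close to \cite{AL,SR}.

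The new ingredient is the linear estimate. It uses a displacement $\xi$, as in the energy principle of ideal MHD \cite{BFKK}, but $\xi$ is defined by the heat equation $(\dt-\Delta)\xi=u$. This plays the role of a normal form, a type of argument already used in the linear setting of \cite{GGV}. The dissipation controls the derivatives of $\xi$ along the field lines only, and we show that the Coriolis force propagates this control along vertical lines. Higher derivatives are estimated by commuting with the heat operator rather than with space derivatives, in the spirit of the use of time derivatives in \cite{MS}.

\subsection{Organization of the paper}

The assumptions are listed in Section \ref{sectass}. The Nash-Moser theorem is stated in Section \ref{sectstatement} and proved in Section \ref{sectproof}, except for the linear estimate, which occupies Section \ref{sectlin}. Section \ref{sectfurther} contains the construction of approximate solutions and a stability property. These results are applied to Taylor's model in Section \ref{sectappl}.

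\subsection{Notations}
- We fix $\nu$, $\kappa$, $T_0>0$, and take $\eps\in[0,1]$, $T\in(0,T_0]$. Constants $C$ may depend on $\nu,\kappa,T_0$, but \emph{not on $\eps$ or $T$}, unless otherwise stated.\\
- $|\cdot|_r$ is the norm of $H^r(\T^3)$, $\|\cdot\|_r$ that of $L^2(\R;H^r(\T^3))$, and $(\cdot,\cdot)$ the scalar product of $L^2(\R\times\T^3)$. The Fourier variables are $(\tau,k)\in\R\times\mathbb Z^3$.\\
- A vector field is \emph{solenoidal} if it is divergence free with zero mean, and $\PP$ is the orthogonal projector onto such fields. For divergence free fields we write $\{\phi,\psi\}=\phi\cdot\nabla\psi-\psi\cdot\nabla\phi=\curl(\psi\times\phi)$. Square brackets denote commutators of operators.\\
- $\phi^g$ is the average of $\phi$ in $x_3$, and $\phi^a=\phi-\phi^g$. A solenoidal field is \emph{geostrophic} if $\phi=\phi^g$. For $u$ solenoidal we set $\cR u=\PP(e\times u)$, so that
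\begin{equation}\label{Cor}
\curl\cR u=-\partial_3u,\qquad (\cR u)^g=0,\qquad |\widehat{u^a}|\leq|k|\,|\widehat{\cR u}|.
\end{equation}
- We set $D=\dt-\Delta$ and $D_\nu=\dt-\nu\Delta$. System (\ref{MHD}) reads $\Phi^\eps(u,B)=0$, with
$$
\Phi^\eps(u,B)=\big(\eps D_\nu u+\eps\PP(u\cdot\nabla u)+\cR u-\PP(B\cdot\nabla B),\ DB-\{B,u\}\big).
$$
- $X^\infty$ is the space of smooth pairs of solenoidal fields on $(-\infty,T]\times\T^3$ which vanish for $t\leq0$, with the norms
$$
|V|_{X^n}=\sum_{2j+|\alpha|\leq2n}|\dt^j\partial_x^\alpha V|_{L^2((0,T)\times\T^3)}\qquad(n\in\N).
$$
- If $c$ is smooth on $\R\times\T^3$ and coincides with a function of $x$ alone for $|t|$ large, then $\hat c$ is a measure, and we set $\wn{c}{n}=\int(1+|\tau|+|k|^2)^n\,d|\hat c|$. This norm controls $|\dt^j\partial_x^\alpha c|_{L^\infty}$ for $2j+|\alpha|\leq2n$.

\subsection{Main assumptions}\label{sectass}

To a smooth divergence free field $B$, with $J=\curl B$, we associate the operators
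$$
\cI\phi=\{B,\phi\},\qquad\cK\phi=\cI\phi+J\times\phi,\qquad\cL b=\PP(B\cdot\nabla b+b\cdot\nabla B).
$$
For $\psi$ solenoidal one has $\int(B\cdot\nabla B)\cdot\psi=-\int B\cdot\{B,\psi\}$. Differentiating with respect to $B$ gives, for $b$ solenoidal,
\begin{equation}\label{adj}
\int\cL b\cdot\psi=-\int\big(b\cdot\cI\psi+B\cdot\{b,\psi\}\big)=-\int b\cdot\cK\psi.
\end{equation}
We define on solenoidal fields
$$
a_B(\phi,\psi)=-\int\cL\cI\phi\cdot\psi=\int\cI\phi\cdot\cK\psi,\qquad Q_B(\phi)=a_B(\phi,\phi).
$$
\begin{definition}\label{defstable}
The field $B$ is a \emph{Taylor state} if $\PP(B\cdot\nabla B)^g=0$. It is \emph{$\kappa$-stable} if $Q_B(\phi)\geq\kappa|\nabla\phi|_0^2$ for all geostrophic $\phi$, and \emph{stable} if this holds for some $\kappa>0$.
\end{definition}

Let $\chi_s$ be the flow of $\phi$. The field $B_s$ transported by $\chi_s$ solves $\partial_sB_s=\{B_s,\phi\}$, so by (\ref{adj}), $Q_B(\phi)$ is the second derivative at $s=0$ of $\frac12|B_s|_0^2=\frac12|B\cdot\nabla\chi_s|_0^2$. Taylor states are thus the critical points of the magnetic energy under geostrophic rearrangements, and stability means that the second variation is coercive. Expanding $\chi_s$ in $s$, one finds for $\phi$ geostrophic
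\begin{equation}\label{Qexpl}
Q_B(\phi)=\int\sum_{i,j\leq2}M_{ij}\,\partial_i\phi\cdot\partial_j\phi-\int(B\cdot\nabla B)^g\cdot(\phi\cdot\nabla\phi),\qquad M_{ij}=(B_iB_j)^g.
\end{equation}
Stability is an open condition in $C^1(\T^3)$, and is invariant under $B\mapsto\lambda B$, $\lambda\neq0$.

\begin{example}
Let $B=\sum_nc_n\cos(k^n\cdot x+\alpha_n)$ be a finite sum, with $k^n\in\mathbb Z^3$, $c_n\cdot k^n=0$, and the $|k^n_3|$ nonzero and distinct. Then $(B\otimes B)^g=\frac12\sum c_n\otimes c_n$ is constant, so that $(B\cdot\nabla B)^g=0$. If the horizontal parts of the $c_n$ span $\R^2$, then $B$ is a stable Taylor state, whatever its size. All Taylor states close to it in $C^1$ are stable as well.
\end{example}

The assumptions below concern a reference state $W=(U,B)$.
\begin{assumption}\label{ass1}
$W$ is smooth on $\R\times\T^3$ and coincides with a function of $x$ alone for $|t|$ large. The fields $U$ and $\dt B$ are solenoidal, and $\dive B=0$.
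\end{assumption}
\begin{assumption}\label{ass2}
The field $B(t)$ is $\kappa$-stable for all $t\in\R$.
\end{assumption}
\begin{assumption}\label{ass3}
The residual $\Phi^\eps(W)$ vanishes to infinite order at $t=0$.
\end{assumption}
Under Assumption \ref{ass3}, the restriction of $\Phi^\eps(W)$ to $[0,T]$, extended by zero for $t<0$, is an element of $X^\infty$.

\section{A Nash-Moser type theorem}

\subsection{Statement of the theorem}\label{sectstatement}

\begin{theorem}\label{thNM}
There exist integers $\ell$ and $m(n)$ $(n\in\N)$ with the following property. For all $K>0$ there is $\eta_0>0$, independent of $\eps\in[0,1]$ and $T\in(0,T_0]$, such that if $\Wa$ satisfies Assumptions \ref{ass1}--\ref{ass3} and
$$
\wn{\Wa}{m(0)}\leq K,\qquad\eta:=|\Phi^\eps(\Wa)|_{X^{2\ell}}\leq\eta_0,
$$
then there exists $V\in X^\infty$ such that $\Phi^\eps(\Wa+V)=0$ on $[0,T]$ and
$$
\forall n\in\N,\qquad|V|_{X^n}\leq C\big(n,K,\wn{\Wa}{m(n)}\big)\,\eta^{7/8}.
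$$
\end{theorem}

\subsection{Proof of the theorem}\label{sectproof}

We begin with the properties of the scale $X^n$. Seeley's operator \cite{Seeley} extends $V\in X^\infty$ to a smooth $V^\sharp$ supported in $0\leq t\leq T+1$. It is bounded for all the norms, uniformly in $T$, since $V$ is defined on a half-line. Using the Fourier transform of $V^\sharp$, one gets the usual interpolation inequalities and
\begin{equation}\label{emb}
\wn{V^\sharp}{n}\leq C(n)|V|_{X^{n+2}}.
\end{equation}
The function $\varphi(\lambda)=\exp(-\lambda^{1/2}e^{-\lambda^{-1/2}})$ is holomorphic and bounded for $\mathrm{Re}\,\lambda>0$. On the imaginary axis it is a Schwartz function, and $\varphi-1$ is flat at $0$. It is therefore the Laplace transform of a real kernel supported in $t\geq0$. Let $\chi\in C_0^\infty(-2,2)$ be equal to $1$ on $[-1,1]$. The Fourier multipliers $\cS_\theta=\varphi(i\tau/\theta)\chi(|k|^2/\theta)$, $\theta\geq1$, then act on $X^\infty$, and for $n\leq n'$,
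\begin{equation}\label{smooth}
|\cS_\theta V|_{X^{n'}}\leq C\theta^{n'-n}|V|_{X^n},\qquad|V-\cS_\theta V|_{X^n}\leq C\theta^{n-n'}|V|_{X^{n'}}.
\end{equation}

We do not invert the exact linearization of $\Phi^\eps$. For $G=(f,g)$ and $Z=(u,b)\in X^\infty$, let $\xi=D^{-1}u$ be the solution of $D\xi=u$ which vanishes for $t\leq0$, and set
$$
\cE(G,Z)=\big(\tfrac12\PP(\curl f^g\times\xi^g),0\big),\qquad
\cP^\eps[W]Z=d\Phi^\eps(W)Z+\cE(\Phi^\eps(W),Z).
$$
The role of the additional term is explained in Remark \ref{remcorr}. The next lemma is the main step; it is proved in Section \ref{sectlin}.
\begin{lemma}\label{lminv}
There is an integer $n_0$ such that, if $W$ satisfies Assumptions \ref{ass1}--\ref{ass2} and $\wn{W}{n_0}\leq K$, then $\cP^\eps[W]$ is a bijection of $X^\infty$ for all $\eps\in[0,1]$. Moreover, if $\cP^\eps[W]Z=G$, then for all $n\in\N$,
$$
|Z|_{X^n}\leq C(n,K)\big(|G|_{X^{n+2}}+\wn{W}{n+3}|G|_{X^2}\big).
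$$
\end{lemma}

Let $\Psi(V)=\Phi^\eps(\Wa+V)$. This is a polynomial map of degree two on $X^\infty$, whose quadratic part we denote by $\cB(V,V)$. Take $\ell=n_0+5$. By (\ref{emb}), there is $\varrho\in(0,1]$ such that $\Wa+V^\sharp$ satisfies Assumptions \ref{ass1}--\ref{ass2}, with $\kappa/2$, whenever $|V|_{X^\ell}\leq\varrho$. For such $V$, write $\cP_V=\cP^\eps[\Wa+V^\sharp]$. The standard tame product estimates and Lemma \ref{lminv} give
\begin{align}
|\Psi(V)|_{X^n}&\leq C_n(1+|V|_{X^{n+\ell}}),\label{t1}\\
|d\Psi(V)Z|_{X^n}&\leq C_n(|Z|_{X^{n+\ell}}+|V|_{X^{n+\ell}}|Z|_{X^\ell}),\label{t2}\\
|\cB(Z,Z')|_{X^n}+|\cE(Z,Z')|_{X^n}&\leq C_n|Z|_{X^{n+\ell}}|Z'|_{X^{n+\ell}},\label{t3}\\
|\cP_V^{-1}G|_{X^n}&\leq C_n(|G|_{X^{n+\ell}}+|V|_{X^{n+\ell}}|G|_{X^\ell}),\label{t4}
\end{align}
with $C_n=C(n,\wn{\Wa}{n+\ell})$.

We may assume that $0<\eta\leq1/2$. Set $\theta_0=1/\eta$, $\theta_{j+1}=\theta_j^{3/2}$, $V_0=0$, and
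$$
Z_j=-\cP_{V_j}^{-1}\Psi(V_j),\qquad V_{j+1}=V_j+\cS_{\theta_j}Z_j.
$$
We prove by induction that, if $\eta$ is small enough,
\begin{itemize}
\item (i)$_j$: $|V_j|_{X^{3\ell}}\leq\varrho$;
\item (ii)$_j$: $|\Psi(V_j)|_{X^{2\ell}}\leq\theta_j^{-1}$.
\end{itemize}
Both properties hold for $j=0$. Assume that they hold up to the rank $j$. For $i\leq j$ and any $\sigma\in\N$, (\ref{t1}), (\ref{t4}) and (\ref{smooth}) give
$$
|Z_i|_{X^\sigma}\leq C(1+|V_i|_{X^{\sigma+2\ell}}),\qquad
1+|V_{i+1}|_{X^{\sigma+2\ell}}\leq C\theta_i^{2\ell}(1+|V_i|_{X^{\sigma+2\ell}}).
$$
Now $\prod_{i'<i}\theta_{i'}\leq\theta_i^2$, and $C^i\leq C'\theta_i$ with $C'$ independent of $i$ and of $\theta_0\geq2$. It follows that
$$
|Z_i|_{X^\sigma}+|\Psi(V_i)|_{X^\sigma}\leq C(\sigma,\wn{\Wa}{\sigma+2\ell})\,\theta_i^{5\ell}.
$$
On the other hand, $|Z_i|_{X^\ell}+|\Psi(V_i)|_{X^\ell}\leq C\theta_i^{-1}$ by (ii)$_i$ and (\ref{t4}). Interpolating, with $\sigma$ large in terms of $n$, we obtain for all $n$
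\begin{equation}\label{decay}
|Z_i|_{X^n}+|\Psi(V_i)|_{X^n}\leq C(n,\wn{\Wa}{m(n)})\,\theta_i^{-7/8},
\end{equation}
for some integer $m(n)$. We enlarge $m(0)$ so that $m(0)\geq m(3\ell+1)$; the constants used in the rest of the induction then depend only on $K$.

Summing (\ref{decay}) gives $|V_{j+1}|_{X^{3\ell}}\leq C\theta_0^{-7/8}$, whence (i)$_{j+1}$. Next,
$$
\Psi(V_{j+1})=d\Psi(V_j)(\cS_{\theta_j}-1)Z_j+\cB(\cS_{\theta_j}Z_j,\cS_{\theta_j}Z_j)-\cE(\Psi(V_j),Z_j).
$$
By (\ref{smooth}), (\ref{t2}), (\ref{t3}) and (\ref{decay}) with $n=3\ell+1$, the $X^{2\ell}$ norm of the right-hand side is at most $C\theta_j^{-7/4}$. This is less than $\theta_j^{-3/2}$ if $\theta_0$ is large, which proves (ii)$_{j+1}$.

Finally, (\ref{decay}) shows that $V_j$ converges in every norm to some $V\in X^\infty$, with $\Psi(V)=0$ and $|V|_{X^n}\leq C\theta_0^{-7/8}$. \qed

\subsection{Proof of Lemma \ref{lminv}}\label{sectlin}

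In this section the constants depend on $K$, and $n_0\geq3$ is large enough for $K$ to control the finitely many derivatives of $W$ which occur in Lemmas \ref{lmform} and \ref{lmenergy}. We set
$$
\Omega=\curl(B\cdot\nabla B),
$$
and denote by $a^s_B$ the symmetric part of $a_B$.

\subsubsection{Properties of the form $a_B$}

\begin{lemma}\label{lmform}
Let $B$ be $\kappa$-stable, and let $\phi,\psi$ be smooth and solenoidal.\\
{\bf i.} One has $a_B(\phi,\psi)-a_B(\psi,\phi)=\int(\Omega\times\phi)\cdot\psi$.\\
{\bf ii.} The matrix $M$ defined in (\ref{Qexpl}) satisfies $M\geq\kappa I$ at every point.\\
{\bf iii.} Let $a=a_B$ or $a=a_B^s$, and $f\in H^r$, $r\in\N$. There is a unique geostrophic $\zeta\in H^1$ such that $a(\zeta,\zeta')=\int f\cdot\zeta'$ for all geostrophic $\zeta'$. One has $|\zeta|_{r+2}\leq C|f|_r$, where $C$ depends on $r$, $\kappa$ and finitely many derivatives of $B$.\\
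{\bf iv.} There are $C_1,C_2>0$ such that $|\cI\phi|_0^2+|\phi|_0^2\leq C_1Q_B(\phi)+C_2|\phi^a|_0^2$.
\end{lemma}
\begin{proof}
{\bf i.} By (\ref{adj}) and the Jacobi identity, the left-hand side is equal to
$$
\int B\cdot\big(\{\cI\phi,\psi\}+\{\phi,\cI\psi\}\big)=\int B\cdot\{B,\{\phi,\psi\}\}=-\int(B\cdot\nabla B)\cdot\curl(\psi\times\phi),
$$
and an integration by parts gives the result.\\
{\bf ii.} Taking $\phi=w(x_1,x_2)e$ in (\ref{Qexpl}) gives $\int M\nabla w\cdot\nabla w\geq\kappa|\nabla w|_0^2$ for all $w$. It remains to choose $w$ localized and rapidly oscillating.\\
{\bf iii.} This follows from the Lax-Milgram theorem and the method of difference quotients, the space of geostrophic fields being translation invariant.\\
{\bf iv.} By the definition of $Q_B$,
\begin{equation}\label{Garding}
Q_B(\phi)\geq\tfrac12|\cI\phi|_0^2-C|\phi|_0^2.
\end{equation}
Let $\zeta_1$, $\zeta_2$ be the geostrophic fields such that $a_B^s(\zeta_1,\zeta')=a_B^s(\phi^a,\zeta')$ and $a^s_B(\zeta_2,\zeta')=\int\zeta_1\cdot\zeta'$ for all geostrophic $\zeta'$. By iii,
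$$
|\zeta_1|_0^2=a_B^s(\phi^a,\zeta_2)\leq C|\phi^a|_0|\zeta_2|_2\leq C|\phi^a|_0|\zeta_1|_0.
$$
Write $\phi=\zeta+\phi'$, with $\zeta=\phi^g+\zeta_1$ and $\phi'=\phi^a-\zeta_1$. Then $|\phi'|_0\leq C|\phi^a|_0$ and $a_B^s(\phi',\zeta)=0$. Applying (\ref{Garding}) to $\phi'$, we get
$$
Q_B(\phi)=Q_B(\zeta)+Q_B(\phi')\geq\kappa|\zeta|_0^2-C|\phi^a|_0^2.
$$
Hence $|\phi|_0^2\leq\frac2\kappa Q_B(\phi)+C|\phi^a|_0^2$, and we conclude with (\ref{Garding}).
\end{proof}

\subsubsection{The energy estimate}

Let $\Gamma=\curl(D_\nu U+U\cdot\nabla U)^g$. By (\ref{Cor}), the curl of the vertical average of the first component of $\Phi^\eps(W)$ is $\eps\Gamma-\Omega^g$. The equation $\cP^\eps[W](u,b)=(f,g)$ therefore reads
\begin{equation}\label{lin}
\left\lbrace
\begin{array}{l}
\eps D_\nu u+\cR u=\cL b-\cZ\xi-\eps\cM u+f,\\
Db=\cI u-\{U,b\}+g,
\end{array}\right.\qquad\xi=D^{-1}u,
\end{equation}
where
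$$
\cZ\xi=-\tfrac12\PP(\Omega^g\times\xi^g),\qquad\cM u=\PP\big(U\cdot\nabla u+u\cdot\nabla U+\tfrac12\Gamma\times\xi^g\big).
$$
We consider (\ref{lin}) on $\R\times\T^3$, and multiply the unknowns and the sources by $e^{-\gamma t}$, $\gamma\geq1$, without changing their names. \emph{Until the end of Section \ref{sectlin}, we thus have $D=\gamma+\dt-\Delta$ and $D_\nu=\gamma+\dt-\nu\Delta$}, and the constants are independent of $\gamma$ unless otherwise stated. We set
$$
\delta=\gamma^{-1/4},\qquad\|\phi\|_*^2=\gamma\|\phi\|_0^2+\|\phi\|_1^2.
$$
The symbol of $D$ is $h=\gamma+i\tau+|k|^2$. Hence $\|D^*\phi\|_r=\|D\phi\|_r$ and
\begin{equation}\label{heat}
\|\phi\|_{r+2}+\delta^{-2}\|\phi\|_{r+1}+\gamma\|\phi\|_r+\|D_\nu\phi\|_r\leq C\|D\phi\|_r.
\end{equation}
Note that the commutators of $D$ with $\cI$, $\cK$ and $\cL$ contain no time derivative, are of order two in $x$, and do not depend on $\gamma$.

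\begin{lemma}\label{lmenergy}
There is $\gamma_0=\gamma_0(K)$ such that the following holds for $\gamma\geq\gamma_0$ and $\eps\in[0,1]$. Let $u,b,f_1,f_2,g\in H^\infty(\R\times\T^3)$ be solenoidal and satisfy, with $\xi=D^{-1}u$,
\begin{equation}\label{model}
\eps D_\nu u+\cR u=F:=\cL b-\cZ\xi+f_1+\sqrt\eps f_2,\qquad Db=\cI u+g.
\end{equation}
Then
$$
\sqrt\eps\|u\|_*+\|b\|_*+\delta^{-1}\|\xi\|_1\leq C\Sigma,\qquad
\Sigma:=\delta\|Df_1\|_{-1}+\delta\|f_2\|_0+\|g\|_{-1}.
$$
\end{lemma}
\begin{proof}
Set $\beta=\cI\xi$, $r=b-\beta$, and
$$
\cN^2=\eps\|u\|_*^2+\|\beta\|_*^2+\gamma\|\xi\|_0^2,\qquad Y=\cN+\Sigma+\|\xi\|_1.
$$
Since $Dr=g-[D,\cI]\xi$, we deduce from (\ref{heat}) that
\begin{equation}\label{estr}
\|r\|_*+\|Dr\|_{-1}\leq C(\Sigma+\|\xi\|_1),\qquad\|b\|_*\leq CY.
\end{equation}
We also have $\|f_1\|_0\leq C\delta^2\|Df_1\|_{-1}\leq C\delta\Sigma$, and therefore
\begin{equation}\label{estF}
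\|F\|_0\leq C(Y+\delta^{-1}\Sigma).
\end{equation}

\noindent$\bullet$ \emph{Control of $\|\xi\|_1$.} We apply $D^{-1}\curl$ to the first equation of (\ref{model}). By (\ref{Cor}),
$$
\partial_3\xi=\eps\curl D_\nu\xi-\curl D^{-1}F.
$$
Let $y=D^{-1}b$, so that $\|y\|_2\leq C\|b\|_0\leq C\delta^2Y$. One has $D^{-1}\cL b=\cL y-D^{-1}[D,\cL]y$. Thus $\curl D^{-1}\cL b$ differs from $B\cdot\nabla\curl y$ by a term whose $\|\cdot\|_1$ norm is at most $C\|y\|_2$. We can therefore write
$$
\partial_3\xi=B\cdot\nabla y_1+y_2+\sqrt\eps\,y_3,
$$
with $y_1=-\curl y$, $y_3=\sqrt\eps\curl D_\nu\xi-\curl D^{-1}f_2$, and
\begin{gather*}
\|y_1\|_1\leq C\delta^2Y,\qquad\|y_2\|_1\leq C(\|b\|_0+\|\xi\|_0+\|f_1\|_0)\leq C\delta Y,\\
\|y_3\|_0\leq C(\sqrt\eps\|u\|_1+\delta^2\|f_2\|_0)\leq CY.
\end{gather*}
Let $\Lambda$ be a scalar differential operator in $x$, of order at most two, with coefficients controlled by $K$. Since $[B\cdot\nabla,\Lambda]$ has order at most two and $B\cdot\nabla\xi=\beta+\xi\cdot\nabla B$, we have
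$$
\|B\cdot\nabla\Lambda\xi\|_{-1}\leq CY,\qquad\|\Lambda\xi\|_{-1}\leq C\|\xi\|_1,\qquad\sqrt\eps\|\Lambda\xi\|_0\leq C\sqrt\eps\|u\|_0\leq C\delta^2Y.
$$
As $B\cdot\nabla$ is skew-adjoint, it follows that
\begin{equation}\label{Lambda}
|(\partial_3\xi,\Lambda\xi)|\leq C(\delta^2Y^2+\delta Y\|\xi\|_1).
\end{equation}
For $i,j\leq2$, let $A_{ij}$ be the periodic function defined by $\partial_3A_{ij}=M_{ij}-B_iB_j$ and $A_{ij}^g=0$. Two integrations by parts give, with summation over $i,j\leq2$,
$$
(M_{ij}\partial_i\xi,\partial_j\xi)=\|B_1\partial_1\xi+B_2\partial_2\xi\|_0^2+2\big(\partial_3\xi,\partial_i(A_{ij}\partial_j\xi)\big).
$$
Here $B_1\partial_1\xi+B_2\partial_2\xi=\beta+\xi\cdot\nabla B-B_3\partial_3\xi$, and $\|\beta\|_0+\|\xi\|_0\leq2\delta^2Y$. We use Lemma \ref{lmform}.ii, and (\ref{Lambda}) with $\Lambda=\partial_3$ and $\Lambda=\partial_iA_{ij}\partial_j$. This gives $\|\xi\|_1^2\leq C(\delta^2Y^2+\delta Y\|\xi\|_1)$. For $\gamma$ large enough we thus have
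\begin{equation}\label{estxi}
\|\xi\|_1\leq C\delta Y,\qquad Y\leq C(\cN+\Sigma).
\end{equation}
From now on we call \emph{admissible} any quantity bounded in absolute value by $C(\delta Y^2+\Sigma Y)$. For instance, $Y\|\xi\|_1$ is admissible.

\smallskip
\noindent$\bullet$ \emph{Control of $\xi^a$.} By (\ref{Cor}) and (\ref{model}), $|\widehat{u^a}|\leq|k|(|\hat F|+C\eps|h||\hat u|)$. Let $\psi$ be one of the fields $\xi$, $\Omega\times\xi$, $\Omega\times\xi^g$. Then $\|\psi\|_1\leq C\|\xi\|_1$ and $\|D\psi\|_0\leq C\|u\|_0$, so that
$$
\sum_k\int|\hat\psi|\,|\widehat{u^a}|\,d\tau\leq C\big(\|\xi\|_1\|F\|_0+\eps\|u\|_0\|u\|_1\big).
$$
The right-hand side is admissible, by (\ref{estF}), (\ref{estxi}) and $\eps\|u\|_0\|u\|_1\leq\delta^2\cN^2$. Since $\max(\gamma,|\tau|)\,|\widehat{\xi^a}|\leq|\widehat{u^a}|$, we conclude that
\begin{equation}\label{ageo}
\gamma\|\xi^a\|_0^2,\quad(\Omega\times\xi,\dt\xi^a)\quad\mbox{and}\quad(\Omega\times\xi^g,\dt\xi^a)\quad\mbox{are admissible.}
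\end{equation}

\noindent$\bullet$ \emph{The energy identity.} We take the scalar product of the first equation of (\ref{model}) with $u=D\xi$. Since $(\cR u,u)=0$ and $b=\cI\xi+r$,
\begin{equation}\label{energy}
\eps(D_\nu u,u)+\int a_B(\xi,D\xi)\,dt+(\cZ\xi,D\xi)=(\cL r,u)+(f_1,u)+\sqrt\eps(f_2,u).
\end{equation}
The right-hand side is admissible. Indeed,
$$
|(f_1,u)|\leq\|Df_1\|_{-1}\|\xi\|_1\leq C\Sigma Y,\qquad\sqrt\eps\,|(f_2,u)|\leq\delta\Sigma\cN,
$$
while (\ref{adj}), (\ref{estr}) and $\|\cK\xi\|_1\leq CY$ give
$$
|(\cL r,u)|=\big|(D^*r,\cK\xi)+(r,[\cK,D]\xi)\big|\leq C(\Sigma+\|\xi\|_1)Y.
$$
We now expand $D\xi=\gamma\xi-\Delta\xi+\dt\xi$ in the second term of (\ref{energy}). The first part gives $\gamma\int Q_B(\xi)\,dt$. For the second, commuting $\Delta$ with $\cI$,
$$
\int a_B(\xi,-\Delta\xi)\,dt=-(\beta,\cK\Delta\xi)=\|\nabla\beta\|_0^2+O(\|\beta\|_1\|\xi\|_1).
$$
For the third, an integration by parts in time gives $\int a^s_B(\xi,\dt\xi)\,dt=O(\|\xi\|_1^2)$. By Lemma \ref{lmform}.i, the antisymmetric part of $a_B$ contributes $\frac12(\Omega\times\xi,\dt\xi)$. Integrating by parts once more in the term $(\Omega\times\xi^a,\dt\xi^g)$, we find
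$$
(\Omega\times\xi,\dt\xi)=(\Omega\times\xi,\dt\xi^a)+(\Omega\times\xi^g,\dt\xi^a)+(\Omega^g\times\xi^g,\dt\xi^g)+O(\|\xi\|_0^2).
$$
The first two terms are admissible by (\ref{ageo}). The third one is cancelled in (\ref{energy}) by
$$
(\cZ\xi,D\xi)=-\tfrac12(\Omega^g\times\xi^g,\dt\xi^g)+O(\|\xi\|_1^2),
$$
where we used that $(\Omega^g\times\xi^g)\cdot\xi^g=0$. We have thus proved that
$$
\eps\gamma\|u\|_0^2+\eps\nu\|\nabla u\|_0^2+\|\nabla\beta\|_0^2+\gamma\int Q_B(\xi)\,dt\leq C(\delta Y^2+\Sigma Y).
$$
Lemma \ref{lmform}.iv and (\ref{ageo}) then yield $\cN^2\leq C(\delta Y^2+\Sigma Y)$. By (\ref{estxi}), it follows that $Y\leq C\Sigma$ for $\gamma$ large enough. The lemma now follows from (\ref{estr}) and (\ref{estxi}).
\end{proof}

\begin{remark}\label{remcorr}
The term $(\Omega^g\times\xi^g,\dt\xi^g)$ cannot be bounded uniformly in $\eps$ by the argument above. It vanishes if $B$ is a Taylor state, but the Nash-Moser iterates need not be Taylor states. This is why $\cE$ was added to the linearization.
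\end{remark}

\subsubsection{Tame estimates}

Let $(\tau,k)=(\tau',k')+(\tau'',k'')$, $h'=h(\tau',k')$ and $q=1+|\tau''|+|k''|^2$. Then $|h|\leq C(|h'|+q)$ and $|h-h'|\leq Cq(1+|k'|)$. Young's inequality therefore gives, for $n\geq1$ and $i=0,1$,
\begin{align}
\|D^n(c\phi)\|_0&\leq C(n)\big(\wn{c}{0}\|D^n\phi\|_0+\wn{c}{n}\|\phi\|_0\big),\label{prod}\\
\|D^i[D^n,c]\phi\|_0&\leq C(n)\big(\wn{c}{1}\|D^{n-1+i}\phi\|_1+\wn{c}{n+i}\|\phi\|_1\big).\label{comm}
\end{align}
Let $Z=(u,b)\in H^\infty(\R\times\T^3)$ solve (\ref{lin}) with source $G=(f,g)$. For $n\geq1$, $D^nZ$ solves (\ref{model}) with the sources
\begin{gather*}
f_1=D^nf+[D^n,\cL]b-[D^n,\cZ]\xi,\qquad f_2=-\sqrt\eps D^n\cM u,\\
g_n=D^ng+[D^n,\cI]u-D^n\{U,b\}.
\end{gather*}
Set
$$
E_n=\sqrt\eps\|D^nu\|_*+\|D^nb\|_*+\delta^{-1}\|D^{n-1}u\|_1,\qquad R_n=\wn{W}{n+2}\|Z\|_1.
$$
We write $\cL b=\PP\dive(B\otimes b+b\otimes B)$, $\cI u=\curl(u\times B)$ and $\{U,b\}=\curl(b\times U)$, and note that $\wn{\Omega}{n+1}+\wn{\Gamma}{n}\leq C\wn{W}{n+2}$. Then (\ref{prod}) and (\ref{comm}) give
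\begin{align*}
\|Df_1\|_{-1}&\leq\|D^{n+1}f\|_0+C\big(\|D^nb\|_1+\|D^{n-1}u\|_1+R_n\big),\\
\|f_2\|_0&\leq C\big(\sqrt\eps\|D^nu\|_1+R_n\big),\\
\|g_n\|_{-1}&\leq\|D^ng\|_0+C\big(\|D^{n-1}u\|_1+\|D^nb\|_0+R_n\big),
\end{align*}
with $C=C(n,K)$. By Lemma \ref{lmenergy},
$$
E_n\leq C(n,K)\big(\|D^{n+1}G\|_0+\delta E_n+R_n\big).
$$
Moreover $\|Z\|_1\leq C\delta E_1$. For $n=1$ the last two terms can thus be absorbed when $\gamma$ is large, and $E_1\leq C\|D^2G\|_0$. For general $n$ we absorb $\delta E_n$ and use the bound on $E_1$. Since $\|D^nZ\|_0\leq CE_{n+1}$, we obtain, for all $n\in\N$ and $\gamma\geq\gamma(n,K)$,
\begin{equation}\label{tame}
\|D^nZ\|_0\leq C(n,K)\big(\|D^{n+2}G\|_0+\wn{W}{n+3}\|D^2G\|_0\big).
\end{equation}

\subsubsection{Solvability}

Let first $\eps>0$ be fixed. Denote by $\mathcal Y_0$ the space of solenoidal pairs in $L^2(\R\times\T^3)$ which vanish for $t<0$, and let $\mathcal Y_1=\mathcal Y_0\cap H^1(\R;L^2)\cap L^2(\R;H^2)$. System (\ref{lin}) defines an operator $\mathcal Y_1\to\mathcal Y_0$ which depends continuously on $\gamma$. It is the sum of the isomorphism $(\eps D_\nu,D)$ and of terms which are bounded from $L^2(\R;H^1)$ to $L^2$, uniformly in $\gamma$. By (\ref{heat}), it is invertible when $\gamma$ is large in terms of $\eps$.

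We apply Lemma \ref{lmenergy} with $f_1=0$, $f_2=\eps^{-1/2}f-\sqrt\eps\cM u$, and $g-\{U,b\}$ in place of $g$. Absorbing the terms which involve $U$, we get $\|Z\|_1\leq C(\eps)\|G\|_0$ for all $\gamma\geq\gamma_1$, where $\gamma_1=\gamma_1(K)$ \emph{does not depend on $\eps$}. By density and the equation, $|Z|_{\mathcal Y_1}\leq C(\eps,\gamma)\|G\|_0$ for all $Z\in\mathcal Y_1$, locally uniformly in $\gamma\geq\gamma_1$. The method of continuity shows that the operator is invertible for all $\gamma\geq\gamma_1$. If $G\in H^\infty$ then $Z\in H^\infty$, because each use of the equation gains a factor $|h|^{1/2}$.

For $G\in X^\infty$, we solve (\ref{lin}) with the source $e^{-\gamma t}G^\sharp$, remove the weight, and restrict to $t\leq T$. This gives $Z\in X^\infty$ with $\cP^\eps[W]Z=G$. For $\eps>0$ such a solution is unique, by the usual parabolic energy estimate and Gronwall's lemma. The estimate of Lemma \ref{lminv} follows from (\ref{tame}), with a fixed $\gamma$ depending only on $n$ and $K$.

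Finally, $\cP^\eps[W]$ is an affine function of $\eps$, and the estimate is uniform. Letting $\eps\to0$ with $Z$ fixed proves the estimate, and hence injectivity, for $\eps=0$. Letting $\eps\to0$ with $G$ fixed, and extracting a convergent subsequence from $\cP^\eps[W]^{-1}G$, proves surjectivity. \qed

\section{Further results}\label{sectfurther}

\subsection{A few remarks}

\subsubsection{Extension of a reference state}\label{sectext}

Let $W=(u,B)$ be a smooth solution of (\ref{MHD}) on $[0,T]$ such that $B(t)$ is stable for each $t$. We may extend it smoothly to a slightly larger interval, keeping the divergence and mean conditions and a uniform stability constant. Let $\sigma\in C_0^\infty(\R)$ take its values in this interval, with $\sigma(t)=t$ on $[0,T]$. Then $W(\sigma(t))$ is an extension of $W$ which satisfies Assumptions \ref{ass1}--\ref{ass2} for some $\kappa>0$.

\subsubsection{Prescribing the time derivatives}\label{sectBorel}

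Let $\Theta_j$ ($j\in\N$) be smooth pairs of fields on $\T^3$. Let $m\geq1$, $N\geq2m+2$, $\rho\in(0,1]$, and let $\eta>0$ satisfy $\eta\geq\max_{j\leq N}|\Theta_j|_N$. Consider Borel's series
$$
\Theta(t)=\Theta_0+\sum_{j\geq1}\chi(t/\rho_j)\frac{t^j}{j!}\Theta_j,
$$
with $\rho_j=\rho$ for $j\leq N$. For $j>n$, the norm $\wn{\cdot}{n}$ of the $j$-th term tends to zero with $\rho_j$. If the $\rho_j$, $j>N$, are small enough, then $\Theta$ is smooth and
$$
\dt^j\Theta(0)=\Theta_j,\qquad\wn{\Theta}{m}\leq C(N,\rho)\eta,\qquad\sup_t|\Theta(t)-\Theta_0|_{C^1}\leq C(N)\rho\eta.
$$

\subsection{A stability property}

The next lemma improves the exponent $7/8$ of Theorem \ref{thNM} to $1$. It will also give uniqueness.

\begin{lemma}\label{lmstab}
Let $\Wa$ satisfy Assumptions \ref{ass1}--\ref{ass3}, and let $n\in\N$. There are $c,C>0$, depending on $n$ and on a bound for $\wn{\Wa}{n+\ell}$ but not on $\eps$ or $T$, such that if $V\in X^\infty$, $\Phi^\eps(\Wa+V)=0$ on $[0,T]$ and $|V|_{X^{n+4\ell}}\leq c$, then
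$$
|V|_{X^n}\leq C|\Phi^\eps(\Wa)|_{X^{n+2\ell}}.
$$
\end{lemma}
\begin{proof}
With $G=\Phi^\eps(\Wa)$, one has $\cP^\eps[\Wa]V=-G-\cB(V,V)+\cE(G,V)$. If $c\leq1$, Lemma \ref{lminv} and (\ref{t3}) give
$$
|V|_{X^n}\leq C\big(|G|_{X^{n+2\ell}}+|V|_{X^{n+2\ell}}^2\big).
$$
Since $|V|^2_{X^{n+2\ell}}\leq C|V|_{X^n}|V|_{X^{n+4\ell}}$, the last term is absorbed when $c$ is small.
\end{proof}

We call \emph{formal solution} a formal power series $\sum_jt^jW_j/j!$ which solves (\ref{MHD}) and whose coefficients are smooth functions on $\T^3$.

\begin{corollary}\label{corstab}
Let $W^0=(u^0,B^0)$ be a smooth solution of Taylor's model on $[0,T]$, with $B^0(t)$ stable for each $t$, and let $s\in\N$. There exist $N\in\N$ and $\eta_1,C>0$, depending on $W^0$, $T$ and $s$, with the following property. Let $\eps\in[0,1]$, $\eta>0$, and let $\sum_jt^jW_j/j!$ be a formal solution such that
$$
\max_{j\leq N}|W_j-\dt^jW^0(0)|_N\leq\eta,\qquad\eps+\eta\leq\eta_1.
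$$
Then (\ref{MHD}) has a smooth solution $W$ on $[0,T]$ with $W(0)=W_0$, and
$$
|W-W^0|_{C^s([0,T]\times\T^3)}\leq C(\eps+\eta).
$$
\end{corollary}
\begin{proof}
Let $n=s+2$, and let $m$ be larger than $m(0)$, $m(n+4\ell)$ and $n+2\ell+1$. Extend $W^0$ as in Section \ref{sectext}. Let $\Theta$ be given by Section \ref{sectBorel}, with $N=2m+2$, $\rho=1$ and $\Theta_j=W_j-\dt^jW^0(0)$. For $\eta_1$ small, $\Wa=W^0+\Theta$ satisfies Assumptions \ref{ass1}--\ref{ass3}, and $\wn{\Wa}{m}\leq C$. Since $\Phi^0(W^0)=0$ on $[0,T]$, one has $|\Phi^\eps(\Wa)|_{X^{n+2\ell}}\leq C(\eps+\eta)$.

Theorem \ref{thNM} provides a solution $\Wa+V$ with $|V|_{X^{n+4\ell}}\leq C\eta_1^{7/8}$. For $\eta_1$ small, Lemma \ref{lmstab} then gives $|V|_{X^n}\leq C(\eps+\eta)$. We conclude with (\ref{emb}).
\end{proof}

\section{Application to Taylor's model}\label{sectappl}

\subsection{The equations}

Taylor's model is the system
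\begin{equation}\label{TM}
\cR u=\PP(B\cdot\nabla B),\qquad\dt B-\Delta B=\{B,u\},\qquad\dive B=0,
\end{equation}
with $u$ solenoidal. By (\ref{Cor}), $B(t)$ must be a Taylor state at all times. Only $B$ is prescribed at $t=0$. The first equation determines $u^a$, and $u^g$ is found by differentiating the constraint in time, as in \cite{Taylor}. The next lemma carries this out at all orders.

\begin{lemma}\label{lmformal}
Let $B_0$ be a smooth, stable Taylor state.\\
{\bf i.} System (\ref{TM}) has a unique formal solution $\sum_jt^jW_j/j!$ with initial field $B_0$. For each $N$ there is $N'$ such that $B_0\mapsto(W_j)_{j\leq N}\in H^N$ is bounded and Lipschitz on every set of $\kappa$-stable Taylor states which is bounded in $H^{N'}$.\\
{\bf ii.} There is a formal series $\sum_{j,n}t^j\eps^nW_{j,n}$, with smooth coefficients, which solves (\ref{MHD}) and whose part of order $\eps^0$ is the series of point i.
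\end{lemma}
\begin{proof}
Let $\cL$ and $\cI$ be associated with $B_0$, and write $W_{j,n}=(u_{j,n},B_{j,n})$. The equations at the order $t^j\eps^n$ have the form
\begin{equation}\label{hier}
\cR u_{j,n}=\cL B_{j,n}+F_{j,n},\qquad(j+1)B_{j+1,n}=\cI u_{j,n}+G_{j,n},
\end{equation}
where $F_{0,0}=-\PP(B_0\cdot\nabla B_0)$. Apart from coefficients of lower order in $\eps$, the other $F_{j,n}$ involve only the $B_{i,n}$ with $i<j$, and $G_{j,n}$ involves only the $B_{i,n}$ with $i\leq j$ and the $u_{i,n}$ with $i<j$. By (\ref{Cor}), the first equation of (\ref{hier}) is solvable if and only if
\begin{equation}\label{compat}
(\cL B_{j,n}+F_{j,n})^g=0,
\end{equation}
and it then determines $u^a_{j,n}$. By Lemma \ref{lmform}.iii, the map $\zeta\mapsto(\cL\cI\zeta)^g$ is a bijection of the space of smooth geostrophic fields.

We argue by induction on $n$ and, for fixed $n$, on $j$. For $j=n=0$, (\ref{compat}) is Taylor's constraint. For $j=0$ and $n\geq1$, we satisfy it by taking $B_{0,n}=\cI\zeta$ with a suitable geostrophic $\zeta$. Suppose that (\ref{compat}) holds at the rank $j$, so that $u^a_{j,n}$ is known. There is then exactly one $u^g_{j,n}$ for which the field $B_{j+1,n}$ given by (\ref{hier}) satisfies (\ref{compat}) at the rank $j+1$. This completes the induction.

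For $n=0$ no choice was made, which proves uniqueness. Each step consists of products, derivatives, the inversion of $\cR$ and the resolution of the problem of Lemma \ref{lmform}.iii. These operations are bounded and Lipschitz, with a finite loss of derivatives, whence the last assertion of i.
\end{proof}

\subsection{Well-posedness of Taylor's model}

\begin{theorem}[Well-posedness of Taylor's model]\label{thWP}
There is an integer $N_0$ such that the following holds. Let $B_0\in C^\infty(\T^3)$ be a $\kappa$-stable Taylor state.\\
{\bf i.} There exist $T>0$, depending only on $\kappa$ and on a bound for $|B_0|_{N_0}$, and a solution $W=(u,B)\in C^\infty([0,T]\times\T^3)$ of (\ref{TM}) such that $B(0)=B_0$ and $B(t)$ is stable for each $t$.\\
{\bf ii.} Let $W$ be such a solution, on any interval $[0,T]$. Then it is the only smooth solution on $[0,T]$ with initial field $B_0$.\\
{\bf iii.} Let $W$ be as in ii and $s\in\N$. There are $N'$, $c$, $C$ such that, for every smooth Taylor state $B_0'$ with $|B_0'-B_0|_{N'}\leq c$, the corresponding solution $W'$ exists on $[0,T]$ and
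$$
|W'-W|_{C^s([0,T]\times\T^3)}\leq C|B_0'-B_0|_{N'}.
$$
\end{theorem}
\begin{proof}
{\bf i.} We take $\eps=0$ and $\nu=T_0=1$. Let $m$ be larger than $m(0)$, $m(\ell)$ and $2\ell+1$, let $N=2m+2$, and let $N_0$ be the integer $N'$ of Lemma \ref{lmformal}.i. Let $\Wa$ be the series of Section \ref{sectBorel} built on the formal solution. If $\rho$ is small in terms of $\kappa$ and $|B_0|_{N_0}$, then $\Wa$ satisfies Assumptions \ref{ass1}--\ref{ass3} with $\kappa/2$, and $\wn{\Wa}{m}\leq K=C(\kappa,|B_0|_{N_0})$.

The derivatives of $\Phi^0(\Wa)$ which enter the $X^{2\ell}$ norm are bounded by $C(K)$, so that $|\Phi^0(\Wa)|_{X^{2\ell}}\leq C(K)T^{1/2}$. Since $\eta_0$ does not depend on $T$, Theorem \ref{thNM} applies for $T$ small. The correction $V$ is small in $X^\ell$, hence $B(t)$ is stable.\\
{\bf ii.} Let $W'$ be another solution, and let $t_1$ be the largest time such that $B=B'$ on $[0,t_1]$. Assume that $t_1<T$, and translate time so that $t_1=0$. By Lemma \ref{lmformal}.i, $W$ and $W'$ have the same Taylor series at this time. Thus $V=W'-W$ defines an element of $X^\infty$ on every short interval $[0,T']$, and $|V|_{X^{4\ell}}\to0$ as $T'\to0$. We apply Lemma \ref{lmstab} with $n=0$, taking for $\Wa$ a fixed extension of $W$ as in Section \ref{sectext}. It gives $V=0$ for $T'$ small, a contradiction. Hence $B=B'$ on $[0,T]$, and $u=u'$ by Lemma \ref{lmformal}.i applied at each time.\\
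{\bf iii.} This follows from Lemma \ref{lmformal}.i and Corollary \ref{corstab} with $\eps=0$.
\end{proof}

\begin{remark}
By point i, the solution can be continued as long as $|B(t)|_{N_0}$ remains bounded and the stability constant of $B(t)$ remains bounded away from zero.
\end{remark}

\subsection{Justification of Taylor's model}

For $\eps>0$, (\ref{MHD}) is a parabolic system. Smooth data $W_0=(u_0,B_0)$ determine a unique maximal smooth solution $W^\eps$, and the derivatives $\dt^jW^\eps(0)$ can be computed from $W_0$ by means of the equations. In general they are unbounded as $\eps\to0$. Following the bounded derivative principle of \cite{BK}, we ask that finitely many of them be close to those of the limit.

\begin{theorem}[Justification of Taylor's model]\label{thjustif}
Let $\nu>0$ and $s\in\N$. Let $W^0=(u^0,B^0)$ be a smooth solution of (\ref{TM}) on $[0,T]$, with $B^0(t)$ stable for each $t$. There exist $N\in\N$ and $\eta_1,C>0$ such that the following holds for $\eps\in(0,1]$.\\
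{\bf i.} If the smooth data $W_0$ are such that
$$
\eta:=\max_{j\leq N}|\dt^jW^\eps(0)-\dt^jW^0(0)|_N\quad\mbox{satisfies}\quad\eps+\eta\leq\eta_1,
$$
then the solution $W^\eps$ of (\ref{MHD}) exists on $[0,T]$, and
$$
|W^\eps-W^0|_{C^s([0,T]\times\T^3)}\leq C(\eps+\eta).
$$
{\bf ii.} There is a polynomial $\eps\mapsto\widetilde W_0^\eps$, with smooth coefficients and $\widetilde W_0^0=W^0(0)$, such that $\eta\leq C\eps$ whenever $|W_0-\widetilde W_0^\eps|_{3N}\leq\eps^{N+1}$. For such data and $\eps$ small, $W^\eps-W^0=O(\eps)$ in $C^s([0,T]\times\T^3)$.
\end{theorem}
\begin{proof}
Point i is Corollary \ref{corstab}, applied to the Taylor series of $W^\eps$ at $t=0$, with $\eps+\eta$ in place of $\eta$.

For ii, let $\widetilde W^\eps=\sum_{j,n\leq N}t^j\eps^nW_{j,n}$ be a truncation of the series given by Lemma \ref{lmformal}.ii for the field $B^0(0)$, and let $\widetilde W_0^\eps=\widetilde W^\eps(0)$. In every Sobolev norm,
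$$
\dt^j\widetilde W^\eps(0)=\dt^jW^0(0)+O(\eps)\quad(j\leq N),\qquad
\dt^j\Phi^\eps(\widetilde W^\eps)(0)=O(\eps^{N+1})\quad(j<N).
$$
The equations express each time derivative of $W^\eps$ at $t=0$ in terms of the previous ones, at the cost of two space derivatives and of one factor $\eps^{-1}$. By induction on $j$,
$$
|\dt^jW^\eps(0)-\dt^j\widetilde W^\eps(0)|_{3N-2j}\leq C\eps^{N+1-j}\qquad(j\leq N),
$$
and therefore $\eta\leq C\eps$.
\end{proof}

\begin{remark}
The equations are invariant under the reflection $x_3\mapsto-x_3$. By uniqueness, smooth symmetric data give solutions in the plane layer $0<x_3<\pi$, with impermeable, perfectly conducting and (for $\eps>0$) stress-free walls. We have not treated spherical domains, buoyancy forcing, ill-prepared data, or Taylor states which are not stable.
\end{remark}

\end{document}
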